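\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\bb}{\mathbf b}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Narrow-band FEM for surface evolutions]{A narrow-band level set finite element method for parabolic surface evolutions of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper analyzes an unfitted finite element method for evolution problems in which a closed hypersurface in $\R^N$ is one of the unknowns. The motion law may be any strongly parabolic system of order $2m$ for the surface and the fields it carries. It may be fully nonlinear and may contain integral terms. Surface diffusion, the Willmore and Helfrich flows, and a Cahn--Hilliard--Helfrich model of two-component membranes are included. The discrete surface is the zero level of a spline of degree $r$, stored on a few layers of cells of a fixed grid. A time step requires one symmetric positive definite solve for each unknown function. For time steps proportional to the mesh size $h$, and for $r$ above an explicit threshold, we prove that the method converges on any time interval on which the exact solution is smooth. After extrapolation in time the error has the optimal order $h^{r+1-m}$ in the energy norm. In $\R^3$, cubic splines suffice for second order laws and quintic splines for quasilinear fourth order laws.
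\end{abstract}

\maketitle

\section{Introduction}
In many models with partial differential equations on a surface, the surface is not known in advance. A lipid membrane relaxes its bending energy while its components separate, and a crystal changes shape by diffusion of atoms along its boundary. The resulting laws of motion are nonlinear and often of fourth order; see \cite{DDE} for a survey.

If the surface is triangulated and its nodes are moved, convergence is known for a number of individual laws. Examples are the mean curvature flow \cite{KLL19,Li26}, its coupling to diffusion on the surface \cite{EGK}, and the Willmore flow \cite{KLL21}. These proofs rely on formulations tailored to the law at hand.

The alternative is to describe the surface by a level set function on a fixed mesh \cite{BCOS} and to compute only in a narrow band around it \cite{AS95,DDEH}. Olshanskii and Safin \cite{OS} extended an elliptic surface equation to a uniformly elliptic equation in a band of width $O(h)$. They proved optimal energy estimates for unfitted elements of any degree, assuming that an accurate discrete level set function is given. The analyses of unfitted methods on moving surfaces in \cite{LOX,RS} make the same assumption. When the surface is an unknown, this accuracy is what has to be proved. The level set function is then differentiated up to four times to obtain the velocity, and it is extended to a new band at every step. Level set algorithms for fourth order flows go back to \cite{CS,Smereka,DR}. We know of no convergence theorem for such an algorithm on closed surfaces.

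The present paper gives one narrow-band method, and one convergence proof, for all strongly parabolic laws of order $2m$. The law may couple the surface to equations posed on it, and the dimension is arbitrary. The method only evaluates the right-hand side of the law. It needs no weak form, no linearization and no evolution equations for the normal or the curvature. It takes $O(h^{-1})$ time steps with $O(h^{1-N})$ unknowns each. Our main result, Theorem~\ref{ThMain}, shows that the discrete surfaces stay embedded and converge. It also shows that the extrapolated solution has the error $O(h^{r+1-m})$ in the norm of $L^\infty(L^2)\cap L^2(H^m)$.

Several ingredients are borrowed. Adding an implicit elliptic term to an explicit step goes back to Douglas and Dupont \cite{DoDu} and was applied to level sets by Smereka \cite{Smereka}. The volume term with normal derivatives is a higher order version of the stabilization in \cite{BHLM,GLR}, which was used as an extension device in \cite{LOX}. Comparing the numerical solution with a truncated expansion in the step size is Strang's argument \cite{Strang}. What makes these fit together is that the linearization of a geometric law contains only tangential derivatives. Its G\aa rding inequality can therefore be used directly on the discrete surface, and the volume term upgrades it to control of the full $H^m$ norm in the band.

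Section~\ref{s_prel} states the problem. Section~\ref{s_form} discusses extended formulations and studies the time step before discretization in space. The method is defined in section~\ref{s_FEM} and analyzed in section~\ref{s_error}. Section~\ref{s_ex} checks the assumptions for specific laws, and section~\ref{s_concl} lists the limitations of the result.

\section{Preliminaries}\label{s_prel}
Fix integers $N\ge2$, $m\ge1$ and $M\ge0$. We write $D^jv$ for the tensor of Cartesian derivatives of order $j$, and $J^jv=(v,Dv,\dots,D^jv)$.

Let $\Sigma$ be a $C^{2m}$ hypersurface bounding a bounded open set in $\R^N$. Let $\bn$ be its outward normal and $\bP=\bI-\bn\otimes\bn$. The tangential gradient $\nabla_\Sigma=\bP\nabla$ acts on tensors componentwise, and $\nabla^j_\Sigma$ is its $j$th iterate. Set $\bH=\nabla_\Sigma\bn$ and $\kappa=\operatorname{tr}\bH$. Integration by parts takes the form
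\begin{equation}\label{ibp}
\int_\Sigma\nabla_\Sigma g\,ds=\int_\Sigma\kappa\,g\,\bn\,ds .
\end{equation}
We equip $H^j(\Sigma)$ with the inner product
\[
(v,w)_{j,\Sigma}=\sum_{i=0}^j\int_\Sigma\nabla_\Sigma^iv\cdot\nabla_\Sigma^iw\,ds
\]
and the corresponding norm $\|\cdot\|_{j,\Sigma}$. The operator $B_\Sigma$ is defined by $(B_\Sigma w,v)_{0,\Sigma}=(w,v)_{m,\Sigma}$. If $w$ is smooth near $\Sigma$, then \eqref{ibp} shows that $B_\Sigma w$ is a polynomial in $J^{2m}w$ and $\bn,\dots,\nabla_\Sigma^{2m-1}\bn$, affine in $\nabla_\Sigma^{2m-1}\bn$.

The signed distance function $d_\Sigma$, negative inside, is of class $C^{2m}$ near $\Sigma$ \cite{Foote}. We extend the normal by $\bn=\nabla d_\Sigma$ and write $\dn=\bn\cdot\nabla$. The closest point projection is $\bp$, and $v^e=v\circ\bp$. For $\bx=\by+s\bn(\by)$ with $\by\in\Sigma$ and $s$ small,
\begin{equation}\label{dist}
d_\Sigma(\bx)=s,\qquad \nabla d_\Sigma(\bx)=\bn(\by),\qquad D\bp(\bx)=(\bI+s\bH(\by))^{-1}\bP(\by).
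\end{equation}

The problem is to find surfaces $\Gamma(t)$ and functions $u(t):\Gamma(t)\to\R^M$, with given initial values, such that
\begin{equation}\label{law}
V=F_0(\bx,t,z,\lambda),\qquad \partial^\circ u_i=F_i(\bx,t,z,\lambda),\quad i=1,\dots,M .
\end{equation}
Here $V$ is the normal velocity, $\partial^\circ$ is the time derivative along normal trajectories, and
\begin{gather*}
z=(\bn,\nabla_\Gamma\bn,\dots,\nabla_\Gamma^{2m-1}\bn,\;u,\nabla_\Gamma u,\dots,\nabla_\Gamma^{2m}u),\\
\lambda=\int_{\Gamma(t)}G(\bx,t,z)\,ds .
\end{gather*}
The function $G$ may be vector valued. We assume that \eqref{law} has a $C^\infty$ embedded solution on $[0,T]$, and that $F_i$ and $G$ are $C^\infty$ near the arguments attained by this solution. The law is called \emph{quasilinear} if $F_i$ and $G$ are affine in the highest entries $(\nabla_\Gamma^{2m-1}\bn,\nabla_\Gamma^{2m}u)$ of $z$. Put
\[
m'=m-1\quad\text{for a quasilinear law},\qquad m'=m\quad\text{otherwise}.
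\]

Let $\phi(t)=d_{\Gamma(t)}$ and $U=(\phi,u^e)$. The function $U$ is smooth on the closure of a space-time tube $\cO=\{|\phi|<\rho_0\}$. Its components are numbered from $0$ to $M$. With $\cF=(-F_0,F_1,\dots,F_M)$ and $E=(1,0,\dots,0)$, the problem becomes
\begin{equation}\label{lawU}
\partial_tU=\cF\quad\text{on }\Gamma(t),\qquad \dn U=E\quad\text{in }\cO .
\end{equation}

For a pair $\Psi=(\chi,w)$ with $\nabla\chi\ne0$, let $\nabla_\chi$ be the tangential gradient along the level sets of $\chi$. Let $z[\Psi](\bx)$ be the value of $z$ for the level set through $\bx$ and the field $w$. It is a smooth function of $J^{2m}\Psi(\bx)$. The derivatives $D^{2m}\Psi$ enter only its highest entries, and they do so affinely.

Perturb a smooth $\Psi$ in the direction $e=(e_0,\dots,e_M)$. The variations of $\bn=\nabla\chi/|\nabla\chi|$ and of a tangential gradient are
\[
\delta\bn=\frac{\nabla_\chi e_0}{|\nabla\chi|},\qquad
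\delta(\nabla_\chi g)=\nabla_\chi\,\delta g-(\bn\cdot\nabla g)\,\delta\bn-(\delta\bn\cdot\nabla g)\,\bn .
\]
By induction on the order, every smooth function $g(\bx,z)$ satisfies
\begin{equation}\label{tang}
\frac{d}{d\epsilon}\,g(\bx,z[\Psi+\epsilon e])\Big|_{\epsilon=0}=\sum_{j=0}^{2m}c_j(\bx)\nabla_\chi^je .
\end{equation}
The coefficients $c_j$ are smooth functions of $\bx$ and of finitely many derivatives of $\Psi$. No normal derivative of $e$ occurs.

Take $\Psi=U(t)$ and $g=\cF$, with $\lambda$ frozen at its exact value. We write the resulting operator \eqref{tang} as $\cL e=\sum_jA_j(\bx,t)\nabla_\phi^je$. The principal symbol of $-\cL$ is the matrix $\sigma(\bx,t,\xi)=(-1)^{m+1}A_{2m}(\bx,t)\,\xi^{\otimes2m}$. We assume that the law is \emph{strongly parabolic}: for some constant positive diagonal matrix $\Lambda$ and some $c>0$,
\begin{equation}\label{parab}
\Lambda\sigma(\bx,t,\xi)\zeta\cdot\zeta\ge c\,|\xi|^{2m}|\zeta|^2
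\end{equation}
for all $t\in[0,T]$, $\bx\in\Gamma(t)$, $\xi\perp\bn$ and $\zeta\in\R^{M+1}$. Multiplying the fields $u_i$ by constants reduces this to $\Lambda=\bI$. The method below commutes with such a scaling, so we take $\Lambda=\bI$ in the proofs.

We call $\Sigma$ \emph{admissible} at time $t$ if it is a normal graph over $\Gamma(t)$ whose height has $C^{2m}$ norm at most $\epsilon_0$. Here $\epsilon_0>0$ is small and fixed. Admissible surfaces have uniform Sobolev constants, and their distance functions are bounded in $C^{2m}$ on a tube of fixed width. For such a surface define
\[
\ell_\Sigma(w,v)=-\sum_{j=0}^{2m}\int_\Sigma A_j(\bx,t)\nabla_\Sigma^jw\cdot v\,ds .
\]

\begin{lemma}\label{L_Gard}
If $\epsilon_0$ is small enough, there are constants $c_0\in(0,1]$ and $C_0$ such that for all admissible $\Sigma$
\begin{equation}\label{Gard}
\begin{aligned}
|\ell_\Sigma(w,v)|&\le C_0\|w\|_{m,\Sigma}\|v\|_{m,\Sigma},\\
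\ell_\Sigma(v,v)&\ge c_0\|v\|^2_{m,\Sigma}-C_0\|v\|^2_{0,\Sigma}.
\end{aligned}
\end{equation}
The first bound also holds for any other coefficients, with a constant proportional to their $C^m$ norm.
\end{lemma}
\begin{proof}
In the terms with $j>m$, apply \eqref{ibp} $j-m$ times. The result contains at most $m$ derivatives of each of $w$, $v$, $A_j$ and $\bn$. This gives the first bound. For $\Sigma=\Gamma(t)$ the second bound is G\aa rding's inequality under the Legendre--Hadamard condition \eqref{parab}, and it is uniform in $t$.

For general $\Sigma$, pull the integrated form and the inner products back to $\Gamma(t)$. Their coefficients depend continuously on the derivatives of the height up to order $m+1\le2m$. Hence they differ from those for $\Gamma(t)$ by amounts that tend to zero uniformly with $\epsilon_0$, and the second bound persists.
\end{proof}

\section{Extensions of the evolution law}\label{s_form}
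We first recall how a motion law is usually extended off the surface. Then we introduce the extension on which the method is based.

\subsection{Review of results}
The classical level set equation $\partial_t\chi+F_0|\nabla\chi|=0$ moves every level set by the given law. By \eqref{tang}, its principal part is degenerate in the normal direction, as is the extended equation of \cite{BCOS}. For the mean curvature flow, the comparison principle compensates for this. It leads to convergence of difference schemes \cite{CL} and to error bounds \cite{Deck}. Fourth order laws and general systems have no comparison principle. Error estimates on a fixed mesh are known for the Willmore flow when the surface is a global graph \cite{DD06}.

A narrow band adds a second difficulty, since it has to follow the surface. The values on new cells come from redistancing and velocity extension \cite{AS95,AS99}, or from a variational extension \cite{ORS}. The paper \cite{ORS} proves stability and accuracy of a single extension step. A convergence proof has to control $O(h^{-1})$ such steps in succession. Recent work on unfitted methods with unknown geometry \cite{BL,FLO,GMZ} concerns boundaries driven by equations in the bulk.

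\subsection{A non-degenerate extended time step}
Let $\tau>0$ be the step size and $\beta>0$ a fixed parameter. Suppose that $U^{\rm old}$ is given at time $t$, and let $\Sigma$ be the zero level of its component $0$. We define $U^{\rm new}$ by
\begin{equation}\label{step}
\begin{aligned}
(I+\tau\beta B_\Sigma)(U^{\rm new}-U^{\rm old})&=\tau\,\cF[U^{\rm old}]&&\text{on }\Sigma,\\
\nabla d_\Sigma\cdot\nabla U^{\rm new}&=E&&\text{near }\Sigma .
\end{aligned}
\end{equation}
Here $\cF[U^{\rm old}]$ is evaluated at time $t$, with $z$ and $\lambda$ computed on $\Sigma$. The first line is an elliptic equation on a known surface, and the second determines the solution off that surface. The step depends on $U^{\rm old}$ only through $\Sigma$ and the values on $\Sigma$.

We shall not need to solve the recursion \eqref{step}. It is enough to satisfy it up to a high power of $\tau$.

\begin{theorem}\label{Th0}
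For every $K\ge0$ there are smooth functions $U_1,\dots,U_K$ on $\overline\cO$, independent of $\tau$ and vanishing on $\Gamma(0)$ at $t=0$, with the following property. Set
\[
U_\tau=(\phi_\tau,u_\tau)=U+\sum_{j=1}^K\tau^jU_j,\qquad W_\tau(t)=\frac{U_\tau(t+\tau)-U_\tau(t)}\tau ,
\]
and let $\Gamma_\tau(t)$ be the zero level of $\phi_\tau(t)$. Then, for small $\tau$ and $0\le t\le T-\tau$,
\begin{align}
(I+\tau\beta B_{\Gamma_\tau(t)})W_\tau(t)-\cF[U_\tau(t)]&=O(\tau^{K+1})&&\text{on }\Gamma_\tau(t),\label{R1}\\
\nabla d_{\Gamma_\tau(t)}\cdot\nabla U_\tau(t+\tau)-E&=O(\tau^{K+1})&&\text{for }|\phi(t)|<\rho_0/2 .\label{R2}
\end{align}
Both estimates hold uniformly, together with any number of spatial derivatives.
\end{theorem}
\begin{proof}
Extend all functions smoothly a little beyond $\overline\cO$. The surface $\Gamma_\tau(t)$ is a normal graph over $\Gamma(t)$ that depends smoothly on $(t,\tau)$. Pull the residual in \eqref{R1} back to $\Gamma(t)$. Both residuals are then smooth in $\tau$ up to $\tau=0$, and their Taylor coefficients do not depend on the extension. We remove these coefficients one at a time.

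For $K=0$ the claim follows from \eqref{lawU}. Assume that it holds for $K-1$. Then the residuals equal $\tau^KR_1+O(\tau^{K+1})$ and $\tau^KR_2+O(\tau^{K+1})$ with smooth $R_1$ and $R_2$. Add a term $\tau^KU_K$, and let $\psi$ be the trace of $U_K$ on $\Gamma(t)$. To leading order, this displaces the surface by $-\tau^K\psi_0\bn$ and changes its distance function by $\tau^K\psi_0^e$. So the coefficient of $\tau^K$ in \eqref{R2} vanishes if
\begin{equation}\label{ode}
\dn U_K=-R_2-\nabla\psi_0^e\cdot\nabla U .
\end{equation}
Integration along normals determines $U_K$ in $\overline\cO$ from $\psi$.

By \eqref{tang}, the coefficient of $\tau^K$ in \eqref{R1} is
\[
R_1+\partial_tU_K-\cL\psi+b\,\psi_0-\partial_\lambda\cF\,\delta\lambda .
\]
The smooth vector $b$ accounts for the displacement of the evaluation point. The variation $\delta\lambda$ is the integral over $\Gamma(t)$ of a linear tangential differential expression in $\psi$. By \eqref{ibp} it equals $\int_{\Gamma(t)}g\,\psi\,ds$ with a smooth matrix $g$. Moreover, $\partial_tU_K=\partial^\circ\psi-V\dn U_K$ on $\Gamma(t)$, and \eqref{ode} expresses $\dn U_K$ through $R_2$ and $\nabla_\Gamma\psi_0$. Thus the coefficient vanishes if
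\[
\partial^\circ\psi=\cL\psi+\cL'\psi+f,\qquad\psi(0)=0 .
\]
Here $f$ is smooth, and $\cL'$ is the sum of a first order operator and an integral operator with a smooth kernel.

After pulling back to $\Gamma(0)$, this is a linear strongly parabolic system with smooth coefficients on a closed manifold. G\aa rding's inequality gives energy estimates in every Sobolev space, so the system has a smooth solution on $[0,T]$. This defines $U_K$.
\end{proof}

\section{Finite element method}\label{s_FEM}
Cover $\R^N$ by a fixed Cartesian grid of closed cubic cells of side $h$. Let $V_h$ be the space of $C^{r-1}$ tensor product splines of degree $r$ on this grid, where
\begin{equation}\label{degree}
r>2m-\frac12+\max\Big\{m',\frac{N-1}2\Big\}.
\end{equation}
In particular $r\ge2m+1$, so that $V_h\subset C^{2m}$. We use a local linear quasi-interpolant $I_h$ onto $V_h$. For smooth $g$ it satisfies, on every cell \cite{Schumaker},
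\begin{equation}\label{interp}
|D^j(g-I_hg)|\le Ch^{r+1-j}\|g\|_{C^{r+1}},\qquad 0\le j\le r .
\end{equation}
The norm on the right is taken over an $O(h)$ neighborhood of the cell. The approximation order in $H^m$ is denoted by
\[
q=r+1-m .
\]

Fix an integer $L\ge\sqrt N$. The band $\omega(\Sigma)$ consists of the cells that meet $\Sigma$ and $L$ layers of cells around them. Equivalently, a cell belongs to $\omega(\Sigma)$ if the concentric cube of side $(2L+1)h$ meets $\Sigma$. The band contains the tube $\{|d_\Sigma|\le Lh\}$. The restriction of $V_h$ to a band $\omega$ is written $V_h(\omega)$.

For functions with $M+1$ components and a parameter $\gamma\in(0,1]$, define
\begin{align*}
a_\Sigma(w,v)&=(w,v)_{0,\Sigma}+\tau\beta\,(w,v)_{m,\Sigma},\\
s_\Sigma(w,v)&=\frac1h(\dn w_0,\dn v_0)_{H^{m-1}(\omega(\Sigma))}
+\frac\gamma h\sum_{i=1}^M(\dn w_i,\dn v_i)_{H^{m-1}(\omega(\Sigma))} .
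\end{align*}
In $s_\Sigma$ the normal is $\bn=\nabla d_\Sigma$. It and its derivatives are obtained from the closest point on $\Sigma$ by \eqref{dist}.

Let $t_n=n\tau$, $\omega^0=\omega(\Gamma(0))$ and $U_h^0=I_hU(0)$ on $\omega^0$. Whenever $U_h^n=(\phi_h^n,u_h^n)$ is known on $\omega^n$, set
\[
\Gamma_h^n=\{\bx\in\omega^n:\ \phi^n_h(\bx)=0\}.
\]
Step $n\ge1$ of the method is the following. Put $\Sigma=\Gamma_h^{n-1}$ and $\omega^n=\omega(\Sigma)$. Find $U_h^n\in V_h(\omega^n)^{M+1}$ such that
\begin{equation}\label{FEmeth}
a_\Sigma(U_h^n-U_h^{n-1},v)+\tau\,s_\Sigma(U_h^n-d_\Sigma E,v)=\tau\,(\cF[U_h^{n-1}],v)_{0,\Sigma}
\end{equation}
for all $v\in V_h(\omega^n)^{M+1}$. The function $d_\Sigma E$ enters only through $\dn d_\Sigma=1$. The problem splits into $M+1$ scalar symmetric linear systems. The old solution is used only on $\Sigma$, so no separate extension to the new cells is needed.

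The scheme has first order in time, and we raise the order by extrapolation. For $l=1,\dots,q$, run \eqref{FEmeth} with the step $\tau/l$ and let $U^n_{h,l}$ be the result at time $t_n$. On the intersection of the $q$ bands define
\begin{equation}\label{extrap}
\widehat U_h^n=(\widehat\phi_h^n,\widehat u_h^n)=\sum_{l=1}^q\alpha_lU_{h,l}^n,\qquad
\alpha_l=\prod_{1\le i\le q,\ i\ne l}\frac l{l-i}.
\end{equation}
The weights satisfy $\sum_l\alpha_l=1$ and $\sum_l\alpha_ll^{-j}=0$ for $1\le j<q$.

\section{Error analysis}\label{s_error}
Throughout this section the time step satisfies
\begin{equation}\label{cfl}
\nu_1h\le\tau\le\nu_0h
\end{equation}
with fixed $0<\nu_1\le\nu_0\le1$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the law, its solution, $r$, $L$ and $\beta$. It does not depend on $h$, $\tau$, $n$, $\gamma$, $\nu_0$, $\nu_1$ or the position of a surface in the grid. Constants that also depend on $\gamma$ are written $C_\gamma$. The mesh size is always below a threshold that may depend on all fixed parameters. For a function on a band $\omega$ we use the scaled norm
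\[
\tn v=h^{-1/2}\|v\|_{H^m(\omega)} .
\]

An admissible surface has area $O(h^{N-1})$ in each cell $K$. So polynomials $w$ of bounded degree satisfy
\begin{equation}\label{inv}
h^{1/2}\|w\|_{L^2(\Sigma\cap K)}+h^{N/2}\|w\|_{L^\infty(K)}+h\|\nabla w\|_{L^2(K)}\lesssim\|w\|_{L^2(K)} .
\end{equation}

The first lemma shows that the extended problem is non-degenerate. The bound \eqref{poinc} is the analogue for our bands of estimates in \cite{BHLM,GLR,LOX}.

\begin{lemma}\label{L_norm}
Let $\Sigma$ be admissible and $\omega=\omega(\Sigma)$. Every continuous piecewise polynomial $w$ of bounded degree on $\omega$ satisfies
\begin{equation}\label{poinc}
\|w\|_{L^2(\omega)}\lesssim h^{1/2}\|w\|_{0,\Sigma}+h\|\dn w\|_{L^2(\omega)} .
\end{equation}
For $v\in V_h(\omega)$ it holds
\begin{equation}\label{equiv}
\tn v\lesssim\|v\|_{m,\Sigma}+h^{-1/2}\|\dn v\|_{H^{m-1}(\omega)}\lesssim\tn v .
\end{equation}
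\end{lemma}
\begin{proof}
The cells that meet $\Sigma$ lie in the tube $\{|d_\Sigma|\le\sqrt Nh\}\subset\omega$. Integration along normals bounds the $L^2$ norm of $w$ on this tube by the right-hand side of \eqref{poinc}.

Let $K\subset\omega$ be any other cell, say with $d_\Sigma>0$ on $K$. Choose a signed coordinate vector $\bb$ with $\bn\cdot\bb\ge1/(2\sqrt N)$ in an $O(h)$ neighborhood of $K$. Put $K_l=K-lh\bb$. Each shift decreases $d_\Sigma$ by at least $h/(2\sqrt N)$, so a cell meeting $\Sigma$ is reached after a bounded number of shifts. All cells before it belong to $\omega$. Indeed, $d_\Sigma>0$ on such a cell, while its enlarged cube contains a translate of a point of $\Sigma$, at which $d_\Sigma\le0$.

Let $\bar\bn$ be the value of $\bn$ at the center of $K_l$. A polynomial that vanishes on the face $K_l\cap K_{l+1}$ and is constant in the transversal direction $\bar\bn$ is zero. Equivalence of norms, compactness in $\bar\bn$ and continuity of $w$ give
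\[
\|w\|_{L^2(K_l)}\lesssim\|w\|_{L^2(K_{l+1})}+h\|\bar\bn\cdot\nabla w\|_{L^2(K_l)} .
\]
Since $|\bn-\bar\bn|\lesssim h$, replacing $\bar\bn$ by $\bn$ adds a term $Ch\|w\|_{L^2(K_l)}$, which is absorbed. Each cell occurs in a bounded number of chains. Summation proves \eqref{poinc}.

The second inequality in \eqref{equiv} follows from \eqref{inv}. For the first, let $1\le j\le m$. The symmetric tensor $D^jv$ is determined by its tangential part and its contraction with $\bn$. Therefore
\[
|D^jv|\lesssim|\nabla_\Sigma^jv|+|\dn D^{j-1}v|+|J^{j-1}v|\quad\text{on }\Sigma .
\]
Freezing $\bn$ on each cell and using \eqref{inv}, we get
\[
h^{1/2}\|\dn D^{j-1}v\|_{0,\Sigma}+h\|\dn D^jv\|_{L^2(\omega)}
\lesssim\|\dn D^{j-1}v\|_{L^2(\omega)}+h\|D^jv\|_{L^2(\omega)} .
\]
Now apply \eqref{poinc} to the components of $D^jv$, and commute $\dn$ with $D^{j-1}$. This gives
\[
\|D^jv\|_{L^2(\omega)}\lesssim h^{1/2}\|v\|_{j,\Sigma}+\|\dn v\|_{H^{j-1}(\omega)}+\|v\|_{H^{j-1}(\omega)}+h\|D^jv\|_{L^2(\omega)} .
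\]
The last term is absorbed. Induction on $j$, starting from \eqref{poinc}, completes the proof.
\end{proof}

By Lemma~\ref{L_norm}, problem \eqref{FEmeth} is positive definite whenever $\Gamma_h^{n-1}$ is admissible. The next lemma measures what is lost when the surface is updated.

\begin{lemma}\label{L_move}
Let $\Sigma$ be admissible and $\omega=\omega(\Sigma)$. Let $\Sigma'$ be the zero level of a function $\chi\in C^{2m}(\omega)$ with $\|\chi-d_\Sigma\|_{W^{m,\infty}(\omega)}\le\delta\le h$. Then for $v\in V_h(\omega)$
\[
\|v\|_{0,\Sigma'}\le\|v\|_{0,\Sigma}+C\delta\tn v,\qquad
\|v\|_{m,\Sigma'}\le\|v\|_{m,\Sigma}+C\delta h^{-1}\tn v .
\]
\end{lemma}
\begin{proof}
The surface $\Sigma'$ consists of the points $\by'=\by+\eta(\by)\bn(\by)$, $\by\in\Sigma$, where $|\eta|+|\nabla_\Sigma\eta|\lesssim\delta$. The ratio of the area elements is $1+O(\delta)$. For $j\le m$, the coefficients of $\nabla_{\Sigma'}^j$ at $\by'$ and of $\nabla^j_\Sigma$ at $\by$ are the same smooth functions of $J^j\chi(\by')$ and $J^jd_\Sigma(\by)$, respectively. These arguments differ by $O(\delta)$, because $d_\Sigma$ is bounded in $C^{m+1}$. Hence
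\[
|\nabla_{\Sigma'}^jv(\by')-\nabla_\Sigma^jv(\by)|\lesssim\delta\max_{[\by,\by']}|J^{j+1}v| .
\]
Integrating and using \eqref{inv}, we find $\|v\|_{j,\Sigma'}\le\|v\|_{j,\Sigma}+C\delta h^{-1/2}\|v\|_{H^{j+1}(\omega)}$. For $j=0$ this is the first claim. For $j=m$, one more inverse estimate gives the second.
\end{proof}

From now on $U_\tau$ is the function of Theorem~\ref{Th0} with $K=r$. Passing from a level set function to the distance function loses no derivatives:

\begin{lemma}\label{L_dist}
Let $\chi_*$ be $\phi(t)$ or $\phi_\tau(t)$, with zero level $\Sigma_*$. Let $\Sigma$ be admissible at time $t$ and be the zero level of a $C^{2m}$ function $\chi$. If $|J^m(\chi-\chi_*)|$ is sufficiently small on $\Sigma$, then
\[
|J^m(d_\Sigma-d_{\Sigma_*})(\bx)|\lesssim|J^m(\chi-\chi_*)(\bp(\bx))|\quad\text{for }\bx\in\omega(\Sigma),
\]
where $\bp$ is the projection onto $\Sigma$.
\end{lemma}
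\begin{proof}
Write $\bx=\by+s\bn(\by)$ with $\by\in\Sigma$. Repeated differentiation of \eqref{dist} shows that $J^md_\Sigma(\bx)$ is a universal smooth function of $s$ and $\nabla_\Sigma^i\bn(\by)$, $i<m$. So it is a smooth function of $s$ and $D\chi(\by),\dots,D^m\chi(\by)$.

Let $\Sigma_c$ be the level set of $\chi_*$ through $\by$. Its level is $c=(\chi_*-\chi)(\by)$. Put $\bx'=\by+s\nabla\chi_*(\by)/|\nabla\chi_*(\by)|$. The same universal function, evaluated for $\chi_*$, gives $J^md_{\Sigma_c}(\bx')$. Thus
\[
|J^md_\Sigma(\bx)-J^md_{\Sigma_c}(\bx')|\lesssim|J^m(\chi-\chi_*)(\by)| .
\]
The function $d_{\Sigma_c}$ is smooth jointly in $c$ and the point. Hence $|J^md_{\Sigma_c}(\bx')-J^md_{\Sigma_*}(\bx)|\lesssim|c|+|\bx-\bx'|\lesssim|J^1(\chi-\chi_*)(\by)|$.
\end{proof}

We compare the numerical solution with the reference sequence
\[
U_*^0=U(0),\qquad U_*^n=U_\tau(t_n)\quad(n\ge1),\qquad W^n=\frac{U_*^n-U_*^{n-1}}\tau .
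\]
Write $U_*^n=(\phi_*^n,u_*^n)$. The functions $U_*^n$ and $W^n$ are bounded with all their derivatives. We have $\Gamma_\tau(0)=\Gamma(0)$, and $U_\tau(0)=U(0)$ on this surface. So \eqref{R1} and \eqref{R2} hold for the reference sequence at every step, including the first. On $\omega^n$ define
\[
e^n=U_h^n-U_*^n,\qquad\theta^n=U_h^n-I_hU_*^n,\qquad X_n=\tn{\theta^n}+h^q .
\]
Note that $\theta^0=0$. By \eqref{degree} we can fix $\iota\in(0,1)$ such that
\begin{equation}\label{mu}
m+\mu+\iota<q-\frac12,\qquad\text{where}\quad\mu=\max\Big\{m',\frac{N-1}2\Big\}+\iota .
\end{equation}
We say that the computation is \emph{regular up to step $n$} if $U_h^0,\dots,U_h^n$ are defined and
\begin{equation}\label{reg}
\tn{\theta^j}\le h^{m+\mu+\iota}\quad\text{for }0\le j\le n .
\end{equation}

\begin{lemma}\label{L_reg}
Let $\nu_0$ be sufficiently small, and let the computation be regular up to step $n$. Then $\Gamma_h^n$ is admissible at time $t_n$. The band $\omega^n$ contains the tube $\{|\phi(t_n)|\le h\}$ and every cell that meets $\Gamma_h^n$. Moreover,
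\begin{gather}
\|U_h^n-U(t_n)\|_{W^{m,\infty}(\omega^n)}\lesssim\tau,\label{Wm}\\
\|J^je^n\|_{0,\Gamma_h^n}+h^{\frac{N-1}2}\|J^je^n\|_{L^\infty(\omega^n)}\lesssim h^{m-j}X_n,\qquad m\le j\le2m .\label{jets}
\end{gather}
If $n\ge1$, then for all $v\in V_h(\omega^n)^{M+1}$
\begin{equation}\label{change}
a_{\Gamma_h^n}(v,v)\le a_{\Gamma_h^{n-1}}(v,v)+C\tau\|v\|_{0,\Gamma_h^{n-1}}\tn v+C\tau\nu_0\tn v^2 .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $n$. The surface that defines $\omega^n$ is a normal graph within distance $C\tau\le h/2$ of $\Gamma(t_n)$. Since $L\ge2$, the band contains the stated tube, and it lies within distance $O(h)$ of $\Gamma(t_n)$.

The $L^\infty$ bound in \eqref{jets} follows from \eqref{interp} and \eqref{inv}. With \eqref{reg} it gives
\begin{equation}\label{small}
\|e^n\|_{W^{m,\infty}(\omega^n)}\lesssim h^{m+\iota},\qquad\|e^n\|_{W^{2m,\infty}(\omega^n)}\lesssim h^\iota .
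\end{equation}
Since $h^{m+\iota}\le\tau$ for small $h$ and $U_*^n-U(t_n)=O(\tau)$, we obtain \eqref{Wm}. Its constant does not depend on the previous steps.

Consequently $\phi_h^n$ vanishes only where $|\phi(t_n)|\le C\tau\le h/2$. It has exactly one zero on each normal segment of the tube. By \eqref{small} and the implicit function theorem, the height of $\Gamma_h^n$ over $\Gamma(t_n)$ is $O(h^\iota)$ in $C^{2m}$. So $\Gamma_h^n$ is admissible. It lies in the interior of $\omega^n$, and therefore the cells that meet it belong to $\omega^n$. Now \eqref{interp} and \eqref{inv} give the remaining part of \eqref{jets}.

Finally, apply Lemma~\ref{L_dist} with $\chi=\phi_h^{n-1}$ and $\chi_*=\phi(t_{n-1})$, and use \eqref{Wm} at steps $n-1$ and $n$. This shows that $\phi_h^n-d_{\Gamma_h^{n-1}}$ is $O(\tau)$ in $W^{m,\infty}(\omega^n)$. Lemma~\ref{L_move} with $\delta=C\tau$ yields \eqref{change}.
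\end{proof}

The next lemma estimates the two nonlinear terms of the error equation. We write $|v|_s^2=s_\Sigma(v,v)$.

\begin{lemma}\label{L_lin}
Let the computation be regular up to step $n-1$, and let $t_n\le T$. Put $\Sigma=\Gamma_h^{n-1}$ and $X=X_{n-1}$, and take $\ell_\Sigma$ at time $t_{n-1}$. Then for all $v\in H^m(\Sigma)^{M+1}$
\begin{multline}\label{lin}
\big|(\cF[U_h^{n-1}],v)_{0,\Sigma}-a_\Sigma(I_hW^n,v)+\ell_\Sigma(\theta^{n-1},v)\big|\\
\lesssim(h^q+h^\iota X)\|v\|_{m,\Sigma}+X\|v\|_{0,\Sigma}.
\end{multline}
Furthermore,
\begin{equation}\label{stab}
|I_hU_*^n-d_\Sigma E|_s\lesssim h^q+h^\iota X+\gamma^{1/2}\tn{\theta_0^{n-1}} .
\end{equation}
\end{lemma}
\begin{proof}
We drop the index $n-1$ and write $W=W^n$. Let $\Sigma_*$ be the zero level of $\phi_*$. Let $\lambda_h$ and $\lambda_*$ be the values of $\lambda$ for $U_h$ and $U_*$.

We begin with the quantity $Q=|J^{2m}e|\,|J^{m+m'}e|$, which will bound all remainders. Choose $p\in[2,\infty)$ such that $H^m(\Sigma)\subset L^p(\Sigma)$ and $m'+(N-1)/p\le\mu$. If $N-1>2m$, the Sobolev exponent has this property. Otherwise any large $p$ does. Interpolating between the $L^1$ and $L^\infty$ bounds for $Q$ given by \eqref{jets}, and using \eqref{reg}, we obtain
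\begin{equation}\label{quad}
\int_\Sigma Q|v|\,ds\lesssim h^{-m-m'-(N-1)/p}X^2\|v\|_{L^p(\Sigma)}\lesssim h^\iota X\|v\|_{m,\Sigma}.
\end{equation}

Let $g(\bx,z)$ be smooth. If $m'=m-1$, assume also that $g$ is affine in the highest entries of $z$. By \eqref{small}, Taylor's formula applies to $g(\bx,z[\,\cdot\,])$ as a function of the derivatives of its argument. Its remainder is $O(Q)$, and its linear term is \eqref{tang} with $\Psi=U_*$.

In the linear term we replace $\nabla_{\phi_*}^j$ by $\nabla_{\phi_h}^j$, which equals $\nabla_\Sigma^j$ on $\Sigma$. The coefficient of $D^ie$ in $\nabla_\chi^je$ is a smooth function of $J^{j-i+1}\chi$. So the replacement costs at most $C\sum_{i=1}^j|D^ie|\,|J^{j-i+1}e_0|$. This is $O(Q)$, since $\min\{i,j-i+1\}\le m$. We have shown that
\begin{equation}\label{taylor}
g(\bx,z[U_h])=g(\bx,z[U_*])+\sum_{j=0}^{2m}c_j(\bx)\nabla_\Sigma^je+O(Q)\quad\text{on }\Sigma ,
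\end{equation}
where the $c_j$ are the smooth coefficients of the linearization at $U_*$.

First take $g=G$ and integrate \eqref{taylor} over $\Sigma$. By Lemma~\ref{L_Gard} and \eqref{quad} with $v=1$, the last two terms contribute $O(X)$. The surface $\Sigma$ is a normal graph over $\Sigma_*$ whose height and slope are bounded pointwise by $C|J^1e_0|$. So the integrals of the smooth function $G(\bx,t_{n-1},z[U_*])$ over $\Sigma$ and $\Sigma_*$ differ by $O(X)$. Hence $|\lambda_h-\lambda_*|\lesssim X$. Replacing $\lambda_h$ by $\lambda_*$ in $\cF[U_h]$ therefore changes the left-hand side of \eqref{lin} by at most $CX\|v\|_{0,\Sigma}$. By \eqref{interp}, replacing $I_hW$ by $W$ changes it by at most $Ch^q\|v\|_{m,\Sigma}$.

After these replacements, the first two terms in \eqref{lin} equal $(g(\cdot,z[U_h]),v)_{0,\Sigma}$, where
\[
g(\bx,z)=\cF(\bx,t_{n-1},z,\lambda_*)-W(\bx)-\tau\beta\,(BW)(\bx,z).
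\]
Here $(BW)(\bx,z)$ is the polynomial expression for $B_\Sigma W$ from section~\ref{s_prel}. Apply \eqref{taylor} to this $g$. The smooth function $g(\cdot,z[U_*])$ is $O(\tau^{r+1})$ on $\Sigma_*$ by \eqref{R1}. Since $\phi_*=-e_0$ on $\Sigma$, it is $O(\tau^{r+1}+|e_0|)$ there, and it contributes at most $CX\|v\|_{0,\Sigma}$. Next, $c_j=A_j+O(\tau)$ in $C^m$. By Lemma~\ref{L_Gard}, the linear term contributes $-\ell_\Sigma(e,v)+O(\tau X\|v\|_{m,\Sigma})$. Finally, $\|e-\theta\|_{m,\Sigma}\lesssim h^q$, and the remainder is covered by \eqref{quad}. This proves \eqref{lin}.

For \eqref{stab}, let $\bn=\nabla d_\Sigma$ and $\bn_*=\nabla d_{\Sigma_*}$. Lemma~\ref{L_dist}, integration along normals, \eqref{inv} and \eqref{small} give
\begin{gather*}
h^{-1/2}\|\bn-\bn_*\|_{H^{m-1}(\omega^n)}\lesssim\|J^me_0\|_{0,\Sigma}\lesssim\tn{\theta_0}+h^q,\\
\|\bn-\bn_*\|_{W^{m-1,\infty}(\omega^n)}\lesssim h .
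\end{gather*}
Both fields have unit length. So \eqref{R2} implies
\begin{align*}
\dn\phi_*^n-1&=(\bn-\bn_*)\cdot(\nabla\phi_*^n-\bn_*)-\tfrac12|\bn-\bn_*|^2+O(\tau^{r+1}),\\
\dn u_*^n&=(\bn-\bn_*)\cdot\nabla u_*^n+O(\tau^{r+1}).
\end{align*}
Moreover, $\nabla\phi_*^n-\bn_*=O(\tau)$ together with its derivatives. By the product rule, the first line contributes at most $C(h^q+hX)$ to $|U_*^n-d_\Sigma E|_s$. The second contributes at most $C\gamma^{1/2}(\tn{\theta_0}+h^q)$. Since $|I_hU_*^n-U_*^n|_s\lesssim h^q$, the bound \eqref{stab} follows.
\end{proof}

We can now estimate the error in the band.

\begin{theorem}\label{Conv1}
Assume \eqref{parab} and \eqref{degree}, and let $\beta\ge\beta_0:=C_0^2/c_0$. There is $\gamma_0>0$, and for each $\gamma\in(0,\gamma_0]$ there is $\nu_0>0$, with the following property. If \eqref{cfl} holds with some $\nu_1>0$ and $h$ is sufficiently small, then the computation is regular up to every step with $t_n\le T$, and
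\begin{equation}\label{band}
\max_{0<t_n\le T}\|\theta^n\|^2_{0,\Gamma_h^{n-1}}+\tau\sum_{0<t_n\le T}\tn{\theta^n}^2\le C_\gamma h^{2q}.
\end{equation}
\end{theorem}
\begin{proof}
The computation is regular up to step $0$. Assume that it is regular up to step $n-1$. Then $\Sigma=\Gamma_h^{n-1}$ is admissible, and $U_h^n$ exists by Lemma~\ref{L_norm}. Define
\[
\mathcal E_n=a_\Sigma(\theta^n,\theta^n),\qquad Z_n^2=\|\theta^n\|_{m,\Sigma}^2+|\theta^n|_s^2,\qquad\mathcal E_0=Z_0=0 .
\]
By \eqref{equiv},
\begin{equation}\label{Z}
\tn{\theta_0^n}\lesssim Z_n,\qquad\tn{\theta^n}\le C_\gamma Z_n .
\end{equation}
The first constant is independent of $\gamma$, because component $0$ has weight one in $s_\Sigma$.

Inserting $U_h^j=\theta^j+I_hU_*^j$ in \eqref{FEmeth} gives the error equation
\begin{equation}\label{erreq}
a_\Sigma(\theta^n-\theta^{n-1},v)+\tau\ell_\Sigma(\theta^{n-1},v)+\tau s_\Sigma(\theta^n,v)=\tau R(v).
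\end{equation}
Here $R(v)$ is the expression estimated in \eqref{lin}, minus $s_\Sigma(I_hU_*^n-d_\Sigma E,v)$. By Lemma~\ref{L_lin} and \eqref{Z},
\begin{multline*}
|R(\theta^n)|\le(C\gamma^{1/2}+C_\gamma h^\iota)Z_{n-1}Z_n+Ch^qZ_n
+C_\gamma Z_{n-1}\mathcal E_n^{1/2}.
\end{multline*}

Take $v=2\theta^n$ in \eqref{erreq} and put $w=\theta^n-\theta^{n-1}$ on $\Sigma$. We have
\[
2a_\Sigma(w,\theta^n)\ge\mathcal E_n-a_\Sigma(\theta^{n-1},\theta^{n-1})+\tau\beta\|w\|^2_{m,\Sigma}.
\]
By \eqref{Gard} and Young's inequality,
\begin{align*}
2\ell_\Sigma(\theta^{n-1},\theta^n)&=2\ell_\Sigma(\theta^n,\theta^n)-2\ell_\Sigma(w,\theta^n)\\
&\ge c_0\|\theta^n\|_{m,\Sigma}^2-\beta_0\|w\|_{m,\Sigma}^2-2C_0\mathcal E_n .
\end{align*}
Since $\beta\ge\beta_0$, the terms with $w$ can be dropped. Estimate \eqref{change} at step $n-1$ gives
\[
a_\Sigma(\theta^{n-1},\theta^{n-1})\le\mathcal E_{n-1}+C_\gamma\tau\,\mathcal E_{n-1}^{1/2}Z_{n-1}+C_\gamma\tau\nu_0Z_{n-1}^2 .
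\]
For $n=1$ this is trivial, since $\theta^0=0$. Collecting the bounds and using Young's inequality once more, we obtain
\begin{multline*}
\mathcal E_n-\mathcal E_{n-1}+c_0\tau Z_n^2
\le\tau\Big(\frac{c_0}8+C\gamma^{1/2}+C_\gamma\nu_0+C_\gamma h^\iota\Big)(Z_n^2+Z_{n-1}^2)\\
+C_\gamma\tau(\mathcal E_n+\mathcal E_{n-1}+h^{2q}).
\end{multline*}

Choose first $\gamma_0$, then $\nu_0$, and then $h$ so that the factor in the large parentheses is at most $c_0/4$. The same inequality holds at all earlier steps. Summation and the discrete Gronwall lemma give
\[
\max_{j\le n}\mathcal E_j+\frac{c_0}2\,\tau\sum_{j=1}^nZ_j^2\le C_\gamma h^{2q},
\]
with a constant independent of $n$. In particular, by \eqref{Z} and \eqref{cfl},
\[
\tn{\theta^n}\le C_\gamma\nu_1^{-1/2}h^{q-1/2}.
\]
By \eqref{mu} the right-hand side is at most $h^{m+\mu+\iota}$ once $h$ is below a threshold independent of $n$. So the computation is regular up to step $n$. This closes the induction and proves \eqref{band}.
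\end{proof}

The main result is the corresponding estimate on the exact surface.

\begin{theorem}\label{ThMain}
Let \eqref{law} have a smooth embedded solution on $[0,T]$ along which it is strongly parabolic. Let the degree $r$ satisfy \eqref{degree}. Choose $\beta$, $\gamma$ and $\nu_0$ as in Theorem~\ref{Conv1}, and let $\nu_1h\le\tau\le\nu_0h$ with a fixed $\nu_1>0$. For all sufficiently small $h$ the following holds, with $C$ independent of $h$, $\tau$ and the position of the grid.
\begin{enumerate}
\item[(i)] Every step \eqref{FEmeth} with $t_n\le T$ is uniquely solvable. The surface $\Gamma_h^n$ is a normal graph over $\Gamma(t_n)$ whose height tends to zero in $C^{2m}$, uniformly in $n$, and
\[
\max_{t_n\le T}\|U_h^n-U(t_n)\|_{W^{m,\infty}(\omega^n)}\le C\tau .
\]
\item[(ii)] The extrapolated solution \eqref{extrap} is defined on the tube $\{|\phi(t_n)|\le h\}$. Its error $\widehat e^{\,n}=\widehat U_h^n-U(t_n)$ satisfies
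\[
\max_{t_n\le T}\|\widehat e^{\,n}\|_{L^2(\Gamma(t_n))}
+\Big(\tau\sum_{t_n\le T}\|\widehat e^{\,n}\|^2_{H^m(\Gamma(t_n))}\Big)^{1/2}\le Ch^{r+1-m}.
\]
The zero level of $\widehat\phi_h^n$ in the tube is a normal graph over $\Gamma(t_n)$, and its height has $L^2$ norm at most $Ch^{r+1-m}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from Theorem~\ref{Conv1}, Lemma~\ref{L_reg} and \eqref{small}.

The cells that meet $\Gamma(t_n)$ belong to $\omega^n$. So for $n\ge1$, \eqref{inv} and \eqref{poinc} give
\[
\|\theta^n\|_{m,\Gamma(t_n)}\lesssim\tn{\theta^n},\qquad
\|\theta^n\|_{0,\Gamma(t_n)}\lesssim\|\theta^n\|_{0,\Gamma_h^{n-1}}+h\tn{\theta^n}.
\]
By \eqref{band}, $h\tn{\theta^n}\le Ch^{q+1/2}$. Together with \eqref{band} and \eqref{interp}, this shows that $e^n$ satisfies the estimate in (ii).

The same is true for each step size $\tau/l$, $l\le q$, since it satisfies \eqref{cfl} with $\nu_1/q$ in place of $\nu_1$. The functions $U_j$ of Theorem~\ref{Th0} do not depend on the step size. By the choice of the weights,
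\[
\sum_{l=1}^q\alpha_lU_{\tau/l}(t_n)=U(t_n)+O(\tau^q)
\]
with all derivatives. This proves the estimate for $\widehat e^{\,n}$. At $n=0$ only the interpolation error is present.

Finally, (i) applied to each run gives $\widehat\phi_h^n=\phi(t_n)+O(\tau)$ in $W^{1,\infty}$ of the tube. So $\dn\widehat\phi^n_h\ge1/2$ there. By \eqref{small} and the last display, $|\widehat\phi_h^n|=o(h)$ on $\Gamma(t_n)$. Hence each normal segment contains exactly one zero of $\widehat\phi_h^n$. Its distance from the foot point $\by$ is at most $2|\widehat\phi_h^n(\by)|=2|\widehat e_0^{\,n}(\by)|$.
\end{proof}

\begin{remark}
The theorem remains true if \eqref{FEmeth} holds only up to a functional bounded by $C\tau h^q\tn v$, for example because of quadrature or an iterative solver. Such a functional adds $C_\gamma h^qZ_n$ to the bound for $R(\theta^n)$.
\end{remark}

\section{Examples}\label{s_ex}
In this section we check \eqref{parab} for several laws. The stated degrees are those required by \eqref{degree} for surfaces in $\R^3$. We use that the linearization of $\kappa$ has the principal part $\Delta_\Gamma e_0$.

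\medskip
\noindent{\it Example 1}. Surface diffusion and the Willmore flow are
\[
V=\Delta_\Gamma\kappa\qquad\text{and}\qquad V=\Delta_\Gamma\kappa+\kappa|\bH|^2-\tfrac12\kappa^3 .
\]
Both are quasilinear with $m=2$ and $\sigma=|\xi|^4$. Theorem~\ref{ThMain} applies for $r\ge5$ and gives the order $h^{r-1}$ in $L^2(H^2)$. The same holds for anisotropic surface diffusion, $V=\Delta_\Gamma\operatorname{div}_\Gamma Dg(\bn)$, with a smooth one-homogeneous energy density $g$. Its symbol is $|\xi|^2\,D^2g(\bn)\xi\cdot\xi$, so we need $D^2g(\bn)$ to be positive on tangent vectors.

\medskip
\noindent{\it Example 2}. The Helfrich flow with fixed area and enclosed volume has the form $V=F+p_1+p_2\kappa$. Here $F$ is the Willmore velocity plus lower order terms. The multipliers $p_1,p_2$ are determined by $\int_\Gamma V=\int_\Gamma\kappa V=0$. If $\kappa$ is not constant on any $\Gamma(t)$, they are smooth functions of
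\[
\lambda=\int_\Gamma(1,\kappa,\kappa^2,F,\kappa F)\,ds .
\]
The law is quasilinear with $\sigma=|\xi|^4$, and $r\ge5$ suffices.

\medskip
\noindent{\it Example 3}. A membrane with two components has the energy
\[
\mathcal H=\int_\Gamma\Big(\frac{b(u)}2\big(\kappa-\kappa_0(u)\big)^2+\frac{\epsilon^2}2|\nabla_\Gamma u|^2+f(u)\Big)ds,
\]
with fixed $\epsilon>0$ and smooth functions $b>0$, $\kappa_0$ and $f$. Consider the Cahn--Hilliard--Helfrich system
\[
V=-\frac{\delta\mathcal H}{\delta\Gamma},\qquad\partial^\circ u+u\kappa V=\Delta_\Gamma\frac{\delta\mathcal H}{\delta u}.
\]
After $V$ is substituted in the second equation, this is a quasilinear law with $m=2$. The velocity contains at most two derivatives of $u$. So $\sigma$ is lower triangular, with diagonal entries $b(u)|\xi|^4$ and $\epsilon^2|\xi|^4$. Condition \eqref{parab} holds with $\Lambda=\operatorname{diag}(1,\delta)$ for small $\delta>0$. Quintic splines give the order $h^4$ for both the shape and the concentration.

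\medskip
\noindent{\it Example 4}. Let $V=-f(\kappa_1,\kappa_2)$, where $f$ is a smooth symmetric function of the principal curvatures. In a principal frame, $\sigma=\sum_i(\partial f/\partial\kappa_i)\xi_i^2$. The theorem applies with $r\ge3$ whenever these partial derivatives are positive. This includes the Gauss curvature flow of surfaces with positive principal curvatures and the inverse mean curvature flow of surfaces with $\kappa>0$. Cubic splines also suffice for the growth model
\[
V=-\kappa+g(u),\qquad\partial^\circ u+u\kappa V=\Delta_\Gamma u+f(u),
\]
whose symbol is triangular as in Example~3.

\medskip
\noindent{\it Example 5}. Surface diffusion driven by a bending energy has the form $V=-\Delta_\Gamma^2\kappa$ plus terms of lower order. It is quasilinear with $m=3$ and $\sigma=|\xi|^6$. The theorem applies for $r\ge8$, still with a time step proportional to $h$.

\section{Conclusions}\label{s_concl}
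We proved convergence of a narrow-band unfitted finite element method for evolutions in which the surface is an unknown. The accuracy of the discrete level set function, which is a hypothesis in \cite{OS,LOX,RS}, is here a conclusion. The only structural property of the law used in the proof is strong parabolicity. Fourth and higher order flows, fully nonlinear flows and coupled systems are therefore covered by the same argument, with optimal order in the energy norm.

The result has the following limitations. It holds while the exact solution is smooth, and the admissible parameters depend on that solution. All equations of a system must have the same order. The time step is bounded below as well as above by a multiple of $h$. The proof uses smooth splines of degree at least $2m+1$ and does not cover Lagrange elements. We have not analyzed a specific quadrature rule on $\Gamma_h^n$, and we report no numerical experiments.

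\begin{thebibliography}{99}

\bibitem{AS95} D. Adalsteinsson and J. A. Sethian, \emph{A fast level set method for propagating interfaces}, J. Comput. Phys. 118 (1995), 269--277.

\bibitem{AS99} D. Adalsteinsson and J. A. Sethian, \emph{The fast construction of extension velocities in level set methods}, J. Comput. Phys. 148 (1999), 2--22.

\bibitem{BCOS} M. Bertalm\'io, L.-T. Cheng, S. Osher, and G. Sapiro, \emph{Variational problems and partial differential equations on implicit surfaces}, J. Comput. Phys. 174 (2001), 759--780.

\bibitem{BHLM} E. Burman, P. Hansbo, M. G. Larson, and A. Massing, \emph{Cut finite element methods for partial differential equations on embedded manifolds of arbitrary codimensions}, ESAIM Math. Model. Numer. Anal. 52 (2018), 2247--2282.

\bibitem{BL} E. Burman and B. Li, \emph{CutFEM for bulk PDE-driven boundary motion described by a level-set function}, arXiv:2611.37506.

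\bibitem{CS} D. L. Chopp and J. A. Sethian, \emph{Motion by intrinsic Laplacian of curvature}, Interfaces Free Bound. 1 (1999), 107--123.

\bibitem{CL} M. G. Crandall and P.-L. Lions, \emph{Convergent difference schemes for nonlinear parabolic equations and mean curvature motion}, Numer. Math. 75 (1996), 17--41.

\bibitem{Deck} K. Deckelnick, \emph{Error bounds for a difference scheme approximating viscosity solutions of mean curvature flow}, Interfaces Free Bound. 2 (2000), 117--142.

\bibitem{DD06} K. Deckelnick and G. Dziuk, \emph{Error analysis of a finite element method for the Willmore flow of graphs}, Interfaces Free Bound. 8 (2006), 21--46.

\bibitem{DDE} K. Deckelnick, G. Dziuk, and C. M. Elliott, \emph{Computation of geometric partial differential equations and mean curvature flow}, Acta Numer. 14 (2005), 139--232.

\bibitem{DDEH} K. Deckelnick, G. Dziuk, C. M. Elliott, and C.-J. Heine, \emph{An $h$-narrow band finite-element method for elliptic equations on implicit surfaces}, IMA J. Numer. Anal. 30 (2010), 351--376.

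\bibitem{DoDu} J. Douglas, Jr. and T. Dupont, \emph{Alternating-direction Galerkin methods on rectangles}, Numerical Solution of Partial Differential Equations II, Academic Press, 1971, 133--214.

\bibitem{DR} M. Droske and M. Rumpf, \emph{A level set formulation for Willmore flow}, Interfaces Free Bound. 6 (2004), 361--378.

\bibitem{EGK} C. M. Elliott, H. Garcke, and B. Kov\'acs, \emph{Numerical analysis for the interaction of mean curvature flow and diffusion on closed surfaces}, Numer. Math. 151 (2022), 873--925.

\bibitem{FLO} M. A. Fern\'andez, B. Li, and M. A. Olshanskii, \emph{Convergence of a CutFEM for fluid--structure interaction with a deforming interface}, arXiv:2608.08140.

\bibitem{Foote} R. L. Foote, \emph{Regularity of the distance function}, Proc. Amer. Math. Soc. 92 (1984), 153--155.

\bibitem{GMZ} W. Gong, C. Ma, and Z. Zhang, \emph{An unfitted finite element method for PDE-constrained shape optimization via shape gradient flow}, arXiv:2604.08917.

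\bibitem{GLR} J. Grande, C. Lehrenfeld, and A. Reusken, \emph{Analysis of a high-order trace finite element method for PDEs on level set surfaces}, SIAM J. Numer. Anal. 56 (2018), 228--255.

\bibitem{KLL19} B. Kov\'acs, B. Li, and C. Lubich, \emph{A convergent evolving finite element algorithm for mean curvature flow of closed surfaces}, Numer. Math. 143 (2019), 797--853.

\bibitem{KLL21} B. Kov\'acs, B. Li, and C. Lubich, \emph{A convergent evolving finite element algorithm for Willmore flow of closed surfaces}, Numer. Math. 149 (2021), 595--643.

\bibitem{LOX} C. Lehrenfeld, M. A. Olshanskii, and X. Xu, \emph{A stabilized trace finite element method for partial differential equations on evolving surfaces}, SIAM J. Numer. Anal. 56 (2018), 1643--1672.

\bibitem{Li26} Y. Li, \emph{Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements}, arXiv:2610.08972.

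\bibitem{ORS} M. A. Olshanskii, A. Reusken, and P. Schwering, \emph{A narrow band finite element method for the level set equation}, arXiv:2407.02950.

\bibitem{OS} M. A. Olshanskii and D. Safin, \emph{A narrow-band unfitted finite element method for elliptic PDEs posed on surfaces}, Math. Comp. 85 (2016), 1549--1570; arXiv:1401.7697.

\bibitem{RS} A. Reusken and H. Sass, \emph{Analysis of a space-time unfitted finite element method for PDEs on evolving surfaces}, arXiv:2401.01215.

\bibitem{Schumaker} L. L. Schumaker, \emph{Spline Functions: Basic Theory}, 3rd ed., Cambridge University Press, 2007.

\bibitem{Smereka} P. Smereka, \emph{Semi-implicit level set methods for curvature and surface diffusion motion}, J. Sci. Comput. 19 (2003), 439--456.

\bibitem{Strang} G. Strang, \emph{Accurate partial difference methods II. Non-linear problems}, Numer. Math. 6 (1964), 37--46.

\end{thebibliography}

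\end{document}
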